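\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defin}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{setup}[thm]{Setup}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\CM}{CM}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\coh}{coh}
\newcommand{\Dsg}{\mathrm{D}_{\mathsf{sg}}}
\newcommand{\Db}{\mathrm{D}^{\mathrm{b}}}
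\newcommand{\Hsg}{\Hom_{\mathsf{sg}}}
\newcommand{\sExt}{\mathcal{E}xt}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}

\begin{document}
\title{\textsc{Finiteness and Rigidity in the Homological Minimal Model Programme}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a complete local Gorenstein $3$-fold with rational singularities. We prove a dichotomy. Either $R$ has indecomposable Cohen--Macaulay modifying modules of unbounded rank, or it has finitely many basic modifying generators, and the maximal ones are in bijection with certain crepant models with one-dimensional fibres. This determines the exact range of the Auslander--McKay correspondence in dimension three. It proves Wemyss's conjecture, that finiteness characterises compound Du Val singularities, whenever $R$ has a noncommutative crepant resolution, and explains why the conjecture fails in general.

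The dichotomy is governed by the rigid modules at the singular points of these models, and we prove two results about them. First, an isolated $\Q$-factorial rational complete intersection $3$-fold has no non-free rigid Cohen--Macaulay modules, extending a theorem of Dao for hypersurfaces. Second, if $R$ is not a complete intersection and its tangent cone is reduced, then such modules always exist, even when $R$ is factorial. Among singularities with reduced tangent cone, this classifies those that are their own noncommutative minimal model.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Setting}
Let $R$ be a complete local Gorenstein $3$-fold with rational singularities. Then $\Spec R$ has finitely many minimal models. Their noncommutative counterparts are the endomorphism rings of the maximal modifying (=MM) modules of Iyama and Wemyss \cite{IW1}, and a basic problem is to decide how closely the two theories match.

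When $R$ is compound Du Val (=cDV), the match is perfect. The Homological MMP of \cite{W} gives a bijection between minimal models and basic MM generators \cite[1.12]{W}, so the latter are finite in number. Wemyss conjectured that this finiteness characterises cDV singularities \cite[1.14]{W}. He showed that if $R$ has a noncommutative crepant resolution (=NCCR), then finiteness at least forces $R$ to be a hypersurface \cite[1.15]{W}.

Some extra hypothesis is needed. By a theorem of Dao \cite{Dao}, the non-cDV singularity $x^3+y^3+z^3+w^4$ has no modifying modules except the free ones. So the real problem is to find all the singularities for which the theory is finite. This includes deciding when a non-free modifying module exists at all, which is hard when there is no torus action, group action or class group from which to build one.

\subsection{The Dichotomy}
We say that $R$ has \emph{finite type} if it has only finitely many basic modifying generators. Equivalently, the set of basic MM generators is finite and non-empty.

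The geometric objects that detect this are not the minimal models. A crepant model $X\to\Spec R$ is called \emph{thin} if $X$ is $\Q$-factorial, the fibres have dimension at most one, and $X$ is regular away from the closed fibre. Thin models always exist, and they are the minimal models exactly when $R$ is cDV. Each carries Van den Bergh's tilting bundle, whose global sections form a modifying generator $N_X$.

\begin{thm}[={\ref{main}}]\label{main intro}
The following are equivalent.
\begin{enumerate}
\item $R$ has finite type.
\item The indecomposable Cohen--Macaulay modifying $R$-modules have bounded rank.
\item For some (equivalently, every) thin model $X$, the singularity category $\Dsg(X)$ has no non-zero rigid objects.
\item For some (equivalently, every) thin model $X$, the module $N_X$ is MM.
\end{enumerate}
\end{thm}

Thus finiteness always has a geometric cause, and it always comes with an Auslander--McKay correspondence.

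\begin{cor}[={\ref{AM}}]
If $R$ has finite type, then $X\mapsto N_X$ is a bijection
\[
\{\mbox{thin models of }\Spec R\}\longrightarrow\{\mbox{basic MM generators of }R\}.
\]
Two models differ by the flop of a single curve if and only if their modules differ in a single indecomposable summand.
\end{cor}

The conjecture then follows whenever the commutative and noncommutative minimal models are derived equivalent.

\begin{cor}[={\ref{NCCR cor}}]
Suppose that $R$ has an NCCR, or that some minimal model of $\Spec R$ is derived equivalent to a ring. Then $R$ has finitely many basic MM generators if and only if it is cDV. In particular, a non-cDV singularity with one NCCR has infinitely many, no two of which are Morita equivalent.
\end{cor}

\subsection{Rigid Modules}
To make \ref{main intro}(3) geometric, we need to know which $\Q$-factorial singularities carry rigid modules. The dividing line turns out to be the complete intersection property.

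\begin{thm}[={\ref{ci thm}, \ref{existence}}]\label{rigid intro}
With $R$ as above,
\begin{enumerate}
\item If $R$ is an isolated complete intersection, then every rigid Cohen--Macaulay module with torsion determinant is free.
\item Suppose that $R$ is not a complete intersection, and that it has reduced tangent cone or multiplicity five. Then $R$ has a non-free rigid Cohen--Macaulay module with trivial determinant.
\end{enumerate}
\end{thm}

Part (2) covers, for example, every $R$ of multiplicity at least five with a simple elliptic or cusp hyperplane section. The idea is to view $\Spec R$ as a point on a family of genus one curves. Contracting components of the central curve lowers the multiplicity until the singularity is Pfaffian, and hence has a tautological rank two module. Tilting then carries this module back to $R$.

The following is a noncommutative counterpart of Reid's characterisation of Gorenstein terminal singularities as the isolated cDV points.

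\begin{cor}[={\ref{terminal}}]
Suppose that the tangent cone of $R$ is reduced. Then $R$ is an MM module over itself if and only if it is a $\Q$-factorial isolated complete intersection.
\end{cor}

Applying \ref{rigid intro} on a thin model gives a geometric test for finite type.

\begin{cor}[={\ref{geometric}}]\label{geometric intro}
Let $X$ be a thin model with isolated singularities, and suppose that its tangent cones are reduced at all points which are not complete intersections. Then $R$ has finite type if and only if $X$ is locally a complete intersection.
\end{cor}

In \S\ref{examples} we exhibit a non-cDV singularity with exactly two MM generators. We also exhibit a crepant resolution whose fibre has no odd cohomology, but which is not derived equivalent to any ring.

\subsection{Generalities}
Three limitations should be noted. We cannot remove the hypothesis on the tangent cone from \ref{rigid intro}(2). When the thin models are singular along curves, \ref{main intro} still holds, but we have no purely geometric form of it. Lastly, we do not prove that MM modules always exist, which is why finite type is defined using all modifying generators.

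Several of the ingredients are due to others. The link between maximality and rigid objects in singularity categories is from \cite{IW2}, and the use of syzygies to produce infinitely many modules is from \cite{Bergh} and \cite[\S6]{W}. Tomonaga \cite{Tom} has shown in great generality that crepant models with one-dimensional fibres embed into modifying generators, and has determined the image for the hypersurfaces $uv=f$. For hypersurfaces, \ref{rigid intro}(1) is essentially Dao's theorem \cite{Dao}, proved using Hochster's theta invariant. Two-periodic versions of that invariant appear in \cite{CLMS}. What is new in codimension two is the correction term in \eqref{Theta}. The geometry of genus one curves used in \S\ref{existence section}, including the appearance of $\mathrm{Gr}(2,5)$, comes from \cite{Smyth,LP,Stevens}.

\subsection{Notation and Conventions}
We work over $\C$. Modules are finitely generated, CM means maximal Cohen--Macaulay, $(-)^*:=\Hom_R(-,R)$, and $\ell$ denotes length. A module $M$ is \emph{rigid} if $\Ext^1(M,M)=0$, and an object $x$ of a triangulated category is \emph{rigid} if $\Hom(x,x[1])=0$. Morphisms in a singularity category are written $\Hsg$. Models are taken up to isomorphism over $\Spec R$.

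\section{General Preliminaries}

This section collects what we need on modifying modules, crepant models and tilting. The results are known, or are variations on known arguments.

\subsection{General Background}

\begin{setup}\label{setup}
Throughout, $(R,\m)$ is a three-dimensional complete local normal Gorenstein $\C$-algebra, with residue field $\C$ and rational singularities.
\end{setup}

A reflexive module $M$ is \emph{modifying} if $\End_R(M)\in\CM R$. It is \emph{MM} if, in addition, $M\oplus G$ is modifying only for $G\in\add M$, and then $\End_R(M)$ is called an MMA. It is a \emph{generator} if $R\in\add M$. Modifying generators are CM, and if $G$ is CM and modifying then $R\oplus G$ is modifying.

\begin{thm}{\cite[4.16--4.18, 5.11]{IW1}}\label{IW facts}
Suppose that $R$ has an MM module $M$.
\begin{enumerate}
\item $\Hom_R(M,-)$ identifies the modifying (respectively, MM) modules with the reflexive partial tilting (respectively, tilting) $\End_R(M)$-modules.
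\item Every modifying module is a summand of an MM module, and all MMAs are derived equivalent.
\item If $R$ has an NCCR, then every MMA is an NCCR.
\end{enumerate}
\end{thm}

By (2), all basic MM modules have the same number of indecomposable summands, and a basic modifying module with that many summands is MM.

The growth statement in the next lemma goes back to Sj\"odin \cite{Sjodin}.

\begin{lemma}\label{growth}
Let $k$ be the multiplicity of $R$. Then exactly one of the following holds.
\begin{enumerate}
\item $R$ is a complete intersection of codimension at most two.
\item $k\geq5$, the embedding dimension is $k+1$, $R$ is not a complete intersection, and every non-free CM module has unbounded Betti numbers.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Q$ be a minimal reduction of $\m$, and let $e$ be the embedding dimension of $(A,\n):=R/Q$. Then $A$ has length $k$, and $R$ has embedding dimension $e+3$. Since $R$ is rational, $\m^3\subseteq Q$ by the Brian\c{c}on--Skoda theorem \cite{LT}. If $e\leq2$ then (1) holds, since Gorenstein ideals of codimension at most two are complete intersections.

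Suppose that $e\geq3$. Then $A$ has Hilbert function $(1,e,1)$, so $k=e+2<2^e$ and $A$ is not a complete intersection. Let $G\in\CM R$ be non-free, let $G_i$ be the $i$th syzygy of the $A$-module $G/QG$, and let $b_i>0$ be its number of generators. For $i\geq1$ we have $G_i\subseteq\n A^{b_{i-1}}$, so $\n^2G_i=0$ and $\ell(\n G_i)\leq b_{i-1}$. Hence $G_{i+1}$ contains $\n^2A^{b_i}$, and the quotient is a vector space of dimension $eb_i-\ell(\n G_i)$. It follows that $b_{i+1}+b_{i-1}\geq3b_i$. No bounded sequence of positive integers satisfies this, as is seen at a large index where the limit superior is attained.
\end{proof}

\subsection{Thin Models}
A \emph{crepant model} is a projective birational morphism $f\colon X\to\Spec R$ with $X$ normal and $\omega_X=f^*\omega_R$. Then $X$ is Gorenstein with rational singularities, so its completed local rings at closed points satisfy \ref{setup}. Write $X^\circ$ for the complement of the closed fibre.

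\begin{defin}
A crepant model is \emph{thin} if $X$ is $\Q$-factorial, the fibres of $f$ have dimension at most one, and $X^\circ$ is regular.
\end{defin}

Equivalently, $X$ is $\Q$-factorial and extracts precisely the crepant divisors whose centre is not $\m$. For every thin model, $X^\circ$ is the minimal resolution of the punctured spectrum, so the groups $\Cl X=\Cl X^\circ$ are all identified.

\begin{prop}\label{MMP}
Thin models exist, and there are finitely many. If $D\in\Cl X^\circ$ has no fixed divisor, then $D$ is nef on some thin model.
\end{prop}
\begin{proof}
For birational morphisms over $\Spec R$, the klt MMP with scaling exists and terminates, and multigraded klt adjoint rings are finitely generated \cite[Theorems A and B]{LM}. The statements now follow as in \cite[1.3.2, 1.4.3]{BCHM}. For existence, run the MMP on a log resolution whose boundary is a small multiple of the unwanted exceptional divisors. Since $K_X=0$ and every divisor class is effective, the Cox ring of $X$ is finitely generated, so $X$ has finitely many small $\Q$-factorial modifications. Finally, the $(K_X+\varepsilon D)$-MMP contracts no divisor, since any such divisor would be fixed in $|D|$.
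\end{proof}

\subsection{Singularity Categories and Tilting}

\begin{lemma}\label{Hom formula}
Let $Y$ be a Gorenstein scheme, projective over a complete local $\C$-algebra, with fibres of dimension at most one. Every object of $\Dsg(Y)$ is isomorphic to a CM sheaf. For a CM sheaf $\cG$, a coherent sheaf $\cF$ and $n\geq2$, there is an exact sequence
\begin{equation}\label{ses}
0\to H^1(\sExt^{n-1}(\cG,\cF))\to\Hsg(\cG,\cF[n])\to H^0(\sExt^n(\cG,\cF))\to0.
\end{equation}
If $\cG$ is locally free outside finitely many closed points $p$, then
\[
\Hsg(\cG,\cG[1])\cong\bigoplus\nolimits_p\Ext^1_{\cO_{Y,p}}(\cG_p,\cG_p).
\]
\end{lemma}
\begin{proof}
The first statement is \cite[1.23]{Orlov1}. Coherent cohomology on $Y$ vanishes in degrees at least two, so $\Hsg(\cG,\cF[n])=\Ext^n_Y(\cG,\cF)$ for $n\geq2$ by \cite[1.21]{Orlov1}. Then \eqref{ses} is the local-to-global spectral sequence. For the last statement, take $n=2$ and let $\cF$ be the kernel of a surjection from a vector bundle to $\cG$.
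\end{proof}

For the rest of this subsection, $f\colon X\to\Spec R$ is a crepant model with fibres of dimension at most one, not necessarily thin. Let $C_1,\hdots,C_n$ be the curves in the closed fibre. By \cite[\S3]{VdB}, $\Pic X\cong\Z^n$, and there is a basic tilting bundle $\cV_X=\cO_X\oplus\bigoplus_{i=1}^n\cN_i$ such that $\cN_i^\vee$ is globally generated and $c_1(\cN_i^\vee)\cdot C_j=\delta_{ij}$. Set
\[
N_i:=H^0(\cN_i),\qquad N=N_X:=H^0(\cV_X),\qquad\Lambda:=\End_X(\cV_X).
\]
Grothendieck duality gives $\mathbf{R}\Hom_R(\Lambda,R)\cong\Lambda$. Thus $\Lambda$ is a Gorenstein order, $\Lambda\cong\End_R(N)$, and $N$ is a basic modifying generator. The tilting equivalence $\Psi\colon\Db(\coh X)\to\Db(\operatorname{mod}\Lambda)$ induces
\[
\Dsg(X)\simeq\Dsg(\Lambda)\simeq\underline{\CM}\,\Lambda.
\]

Call a reflexive module $G$ \emph{$N$-local} if $G_\p\in\add N_\p$ for all $\p\neq\m$. If $X$ is thin then every reflexive module is $N$-local. Indeed $\Lambda_\p$ then has finite global dimension, so the CM $\Lambda_\p$-module $\Hom_R(N,G)_\p$ is projective.

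\begin{lemma}[{cf.\ \cite[\S4]{IW1}, \cite{IW2}}]\label{rigid lemma}
With notation as above,
\begin{enumerate}
\item Let $G$ be modifying and $N$-local, and set $T:=\Hom_R(N,G)$. Then $\Ext^1_\Lambda(T,T)=0$, the syzygy $\Omega T$ is CM, and $T$ is rigid in $\Dsg(\Lambda)$.
\item If $X$ is thin, the indecomposable rigid objects of $\underline{\CM}\,\Lambda$ are the modules $\Hom_R(N,G)$, where $G\notin\add N$ is indecomposable and $N\oplus G$ is modifying.
\end{enumerate}
\end{lemma}
\begin{proof}
For any reflexive $G$, set $T:=\Hom_R(N,G)$ and choose $0\to\Omega T\to P\to T\to0$ with $P$ projective. By reflexive equivalence there is an exact sequence
\begin{equation}\label{depth seq}
0\to\End_R(G)\to\Hom_\Lambda(P,T)\to\Hom_\Lambda(\Omega T,T)\to\Ext^1_\Lambda(T,T)\to0,
\end{equation}
whose middle terms have depth at least two.\\
(1) The last term of \eqref{depth seq} has finite length, so it vanishes by the depth lemma. Since $T$ has depth at least two, $\Omega T$ is CM. Further, $\Ext^1_\Lambda(\Omega T,\Omega T)=\Ext^2_\Lambda(T,\Omega T)$ sits in an exact sequence between $\Ext^1_\Lambda(T,T)=0$ and $\Ext^2_\Lambda(T,P)=\Ext^1_\Lambda(\Omega T,P)=0$.\\
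(2) Every CM $\Lambda$-module has the form $T=\Hom_R(N,G)$ with $G$ reflexive, and then $\Hom_R(G,N)\cong T^*$ is CM too. By \eqref{depth seq}, $\End_R(G)$ is CM if and only if $\Ext^1_\Lambda(T,T)=0$.
\end{proof}

For a reflexive module $G$, define
\[
\delta(G):=c_1(f^*G^*/\mathrm{torsion})\in\Cl X^\circ=\Cl X.
\]
This class has no fixed divisor, since $f^*G^*$ is globally generated. It is additive on exact sequences that split locally on the punctured spectrum, and $\delta(N_i)=c_1(\cN_i^\vee)$.

\begin{lemma}\label{nef lemma}
Let $G$ be CM, modifying and $N$-local. If $\Hom_R(N,G)$ is zero in $\Dsg(\Lambda)$, and $\delta(G)$ is $\Q$-Cartier and nef, then $G\in\add N$.
\end{lemma}
\begin{proof}
Set $T:=\Hom_R(N,G)$. Then $\Omega T$ is CM of finite projective dimension, hence projective. So the minimal projective resolution $d\colon P_1\to P_0$ of $T$ comes from an exact sequence
\[
0\to N^1\to N^0\to G\to0
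\]
with $N^0,N^1\in\add N$. Since $\Ext^1_\Lambda(T,T)=0$, every map $P_1\to P_0$ is a sum of two maps that factor through $d$, and so lies in the radical. Hence $N^0$ and $N^1$ have no common summand.

The sequence splits locally away from $\m$, so $\delta(G)=\delta(N^0)-\delta(N^1)$. If $N_i$ were a summand of $N^1$, then $\delta(G)\cdot C_i<0$. Thus $N^1$ is free, and the sequence splits because $G$ is CM.
\end{proof}

\section{Rigidity and Complete Intersections}

In this section we prove \ref{rigid intro}(1). Given a rigid module $G$, we build an additive function which is positive on $G$, and then show that no such function exists.

\subsection{Additive Functions}

\begin{lemma}\label{additive}
Let $\theta\colon K_0(\operatorname{mod}R)\to\Z$ be a homomorphism with $\theta(R)=0$. Then $\theta(G)=0$ whenever $\det G\in\Cl R$ is torsion.
\end{lemma}
\begin{proof}
The kernel of $(\operatorname{rank},\det)\colon K_0(\operatorname{mod}R)\to\Z\oplus\Cl R$ is generated by modules of dimension at most one \cite[VII.4.7]{Bourbaki}, so it suffices to show that $\theta$ kills these. The class of $R/\m$ is torsion, as is seen by multiplying a one-dimensional quotient domain by a parameter.

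Now let $R/\p$ have dimension one. Choose a height one prime inside $\p$, and let $S$ be the normalisation of the corresponding surface. Restriction of scalars, applied to the curves on $\Spec S$ and followed by $\theta$, gives a homomorphism $\Cl S\to\Z$. But $\Cl S$ has a divisible subgroup of finite index, namely $\Pic^0$ of a resolution \cite{Mumford}, so this homomorphism is zero. A curve on $\Spec S$ lying over $\p$ has class a positive multiple of $[R/\p]$, modulo finite length modules. Hence $\theta(R/\p)=0$.
\end{proof}

The following is Dao's argument \cite{Dao}, which \ref{growth} makes available here.

\begin{prop}\label{bounded}
Let $G\in\CM R$ be rigid and locally free on the punctured spectrum, with torsion determinant and bounded Betti numbers. Then $G$ is free.
\end{prop}
\begin{proof}
Suppose not. By \ref{growth}, $R$ is a complete intersection, so after deleting free summands $\Omega^2G\cong G$ by \cite[4.1]{Eisenbud}. Hence
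\[
\theta(M):=\ell\Ext^2_R(G,M)-\ell\Ext^1_R(G,M)
\]
is additive on short exact sequences, and $\theta(R)=0$. But $\theta(G)=\ell\,\underline{\End}_R(G)>0$, contradicting \ref{additive}.
\end{proof}

\subsection{Codimension Two}
Here the Betti numbers may grow linearly, and the analogue of $\theta$ is no longer additive. Its failure to be additive is measured on the generic member of the pencil of equations, so we first describe that member.

\begin{lemma}\label{simple}
Suppose that $R=\C[[x_1,\hdots,x_5]]/(g_1,g_2)$ is an isolated singularity of embedding dimension five. Let $K$ be an algebraic closure of $\C(t)$. Then $K[[x_1,\hdots,x_5]]/(g_1+tg_2)$ is a simple singularity.
\end{lemma}
\begin{proof}
By finite determinacy we may assume that the $g_i$ are polynomials. A complete intersection of codimension $r$ is rational if and only if its minimal exponent exceeds $r$ \cite[1.1]{CDM}. In our case, that exponent equals the minimal exponent of the function $sg_1+tg_2$ on the locus $(s,t)\neq(0,0)$ \cite[1.1]{CDMO}. It does not drop on restriction to a general fibre of the projection to $(s,t)$.

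So for general $\lambda\in\C$, the isolated singularity $g_1+\lambda g_2$ has minimal exponent greater than two. Its spectrum is symmetric about $5/2$, and hence lies in the open interval $(2,3)$. Its intersection form is therefore definite, which characterises simple singularities \cite{AGV}. The geometric generic member is then also simple.
\end{proof}

By Kn\"orrer periodicity \cite{Knorrer}, the singularity category of the ring in \ref{simple} is $\underline{\CM}\,A$ for some Kleinian singularity $A$. Let $\mathsf{C}$ be the corresponding Cartan matrix, of finite ADE type. For $E\in\underline{\CM}\,A$, let $[E]$ be the vector of multiplicities of the indecomposables in $E$, and set
\[
h(E,F):=[E]^{\mathrm{T}}\mathsf{C}^{-1}[F].
\]
All entries of $\mathsf{C}^{-1}$ are positive, so $h(E,F)>0$ whenever $E$ and $F$ are non-zero.

\begin{lemma}\label{h lemma}
For every triangle $F'\to F\to F''\to F'[1]$ in $\underline{\CM}\,A$, the image of $\Hom(E,F'')\to\Hom(E,F'[1])$ has length $h(E,F')+h(E,F'')-h(E,F)$.
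\end{lemma}
\begin{proof}
Represent the triangle by a short exact sequence of CM modules. The image in question is the value at $E$ of the functor $I$ defined by
\[
0\to\Hom_A(-,F')\to\Hom_A(-,F)\to\Hom_A(-,F'')\to I\to0.
\]
This is a finite length module over the Auslander algebra, and it vanishes on $A$. The simple functor at a non-free indecomposable is resolved by its almost split sequence. By the McKay correspondence \cite{Auslander}, the class of that resolution, modulo free modules, is the corresponding column of $\mathsf{C}$. Hence $[F']+[F'']-[F]=\mathsf{C}\,\underline{\dim}\,I$.
\end{proof}

The following is the main result of this section.

\begin{thm}\label{ci thm}
Suppose that $R$ is an isolated complete intersection. If $G\in\CM R$ is rigid and $\det G$ is torsion, then $G$ is free.
\end{thm}
\begin{proof}
If $R$ is a hypersurface, this is \ref{bounded}. So by \ref{growth} we may assume that $R=S/(g_1,g_2)$ is as in \ref{simple}, with $S=\C[[x_1,\hdots,x_5]]$. Let $Y\subset\PP^1_S$ be the hypersurface $sg_1+tg_2=0$. There is a triangle equivalence $\Dsg(R)\simeq\Dsg(Y)$ by \cite[2.1]{Orlov2} and \cite[Appendix A]{BW}. Suppose that $G$ is not free, and let $\cG$ be a CM sheaf on $Y$ representing it.

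The singular locus of $Y$ is the closed fibre $\PP^1$. Let $\eta$ be its generic point. Passing to the stalk at $\eta$, and extending scalars as in \ref{simple}, gives an exact functor $\cF\mapsto\cF_\eta$ from $\Dsg(Y)$ to $\underline{\CM}\,A$. The extension of scalars preserves lengths. For $\cF\in\coh Y$ and $i\geq1$, set $\cE^i(\cF):=\sExt^i(\cG,\cF)$, which is supported on $\PP^1$. Since $Y$ is a divisor with normal bundle $\cO(1)$, we have $[2]\cong(1)$ on $\Dsg(Y)$. Likewise $\cE^{i+2}(\cF)\cong\cE^i(\cF)(1)$, compatibly with connecting maps. Define
\begin{equation}\label{Theta}
\Theta(\cF):=\chi(\cE^2(\cF))-\chi(\cE^3(\cF))+h(\cG_\eta[-1],\cF_\eta).
\end{equation}

We claim that $\Theta$ is additive. Given $0\to\cF'\to\cF\to\cF''\to0$, let $\cI^i$ be the image of the connecting map $\cE^i(\cF'')\to\cE^{i+1}(\cF')$. For $i\geq2$,
\[
\chi(\cE^i(\cF'))+\chi(\cE^i(\cF''))-\chi(\cE^i(\cF))=\chi(\cI^{i-1})+\chi(\cI^i).
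\]
Since $\cI^3\cong\cI^1(1)$, the first two terms of \eqref{Theta} contribute
\[
\chi(\cI^1)-\chi(\cI^3)=-\ell(\cI^1_\eta)
\]
to $\Theta(\cF')+\Theta(\cF'')-\Theta(\cF)$. By \ref{h lemma} the third term contributes $\ell(\cI^1_\eta)$, proving the claim.

As $\Theta$ vanishes on vector bundles, $(\det\mathsf{C})\,\Theta$ is an integer valued homomorphism on $K_0(\Dsg(Y))\cong K_0(\operatorname{mod}R)/\Z[R]$. Thus $\Theta(\cG)=0$ by \ref{additive}.

On the other hand, write $\cE^i:=\cE^i(\cG)$. Rigidity says that $\Hsg(\cG,\cG(-1)[3])=0$, so $H^1(\cE^2(-1))=0=H^0(\cE^3(-1))$ by \eqref{ses}. Since $\underline{\CM}\,A$ is $1$-Calabi--Yau, $\cE^2$ and $\cE^3$ have the same length at $\eta$. Hence
\[
\chi(\cE^2)-\chi(\cE^3)=\chi(\cE^2(-1))-\chi(\cE^3(-1))\geq\dim H^0(\cE^2(-1)).
\]
If $\cG_\eta\neq0$, the last term of \eqref{Theta} is positive. If $\cG_\eta=0$, then $\cE^2$ has finite length. It is non-zero, since its stalks are the stable endomorphism rings of the stalks of $\cG$, so $H^0(\cE^2(-1))\neq0$. In either case $\Theta(\cG)>0$, a contradiction.
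\end{proof}

\section{Finite Type and Thin Models}

\subsection{The Dichotomy}
A rigid object of $\Dsg(X)$ can be moved in two ways, by line bundles and by the shift. Bounding ranks under the first forces its support to be finite. Bounding them under the second puts us in the situation of \ref{bounded}.

\begin{prop}\label{key}
Suppose that the indecomposable CM modifying $R$-modules have bounded rank, and let $X$ be a thin model. Then $\Dsg(X)$ has no non-zero rigid objects.
\end{prop}
\begin{proof}
We first claim that, for any $\cF\in\coh X$ supported on the closed fibre,
\begin{equation}\label{bound}
\sup\{\dim_\C\Hsg(\cG,\cF[2])\mid\cG\in\Dsg(X)\mbox{ indecomposable and rigid}\}<\infty.
\end{equation}
The complex $\Psi\cF$ is built from finitely many shifts of simple $\Lambda$-modules, and the class of indecomposable rigid objects is closed under shifts. So it suffices to bound $\dim\Hsg(T,S)$, where $S$ is simple and $T\in\CM\Lambda$ is indecomposable and rigid. This space is a quotient of $\Hom_\Lambda(T,S)$. By \ref{rigid lemma}(2) and the hypothesis, $T$ has bounded rank over $R$. A CM $R$-module of rank $r$ needs at most $kr$ generators, where $k$ is the multiplicity of $R$, so the claim follows.

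Now let $\cG$ be a CM sheaf which is indecomposable and rigid in $\Dsg(X)$. Its non-free locus lies in the closed fibre. Suppose that this locus contains a curve $C$, and let $\cL$ be ample. Then $\sExt^2(\cG,\cO_C)$ is non-zero at the generic point of $C$, and \eqref{ses} gives a surjection
\[
\Hsg(\cG\otimes\cL^{-j},\cO_C[2])\to H^0(\sExt^2(\cG,\cO_C)\otimes\cL^j).
\]
The target has unbounded dimension as $j\to\infty$, contradicting \eqref{bound}. Thus $\cG$ is locally free outside finitely many closed points.

Let $p$ be a point at which $\cG$ is not free, and let $G$ be the completion of $\cG_p$. Then $G$ is locally free on the punctured spectrum, and it is rigid by \ref{Hom formula}. Its determinant is torsion, since $X$ is $\Q$-factorial. By \eqref{ses}, for $i\geq0$ its $(i+2)$th Betti number is $\dim\Hsg(\cG[-i],\cO_p[2])$, which is bounded by \eqref{bound}. So $G$ is free by \ref{bounded}, a contradiction.
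\end{proof}

\begin{thm}\label{main}
With the setup in \ref{setup}, the following are equivalent.
\begin{enumerate}
\item $R$ has finite type.
\item The indecomposable CM modifying $R$-modules have bounded rank.
\item For some (equivalently, every) thin model $X$, the category $\Dsg(X)$ has no non-zero rigid objects.
\item For some (equivalently, every) thin model $X$, the module $N_X$ is MM.
\end{enumerate}
In this case, a CM modifying module $G$ lies in $\add N_X$ if and only if $\delta(G)$ is nef on $X$.
\end{thm}
\begin{proof}
For a fixed $X$, (3) and (4) are equivalent by \ref{rigid lemma}(2). The number of summands of $N_X$ is $1+\operatorname{rank}\Pic X=1+\operatorname{rank}\Cl X^\circ$, which does not depend on $X$. So by \ref{IW facts}, if one $N_X$ is MM then they all are.

(1)$\Rightarrow$(2) is clear, and (2)$\Rightarrow$(3) is \ref{key}. Assume (3). Then the final statement follows from \ref{rigid lemma}(1) and \ref{nef lemma}. If $M$ is any modifying generator, $\delta(M)$ is nef on some thin model $X$ by \ref{MMP}, and so $M\in\add N_X$. There are finitely many thin models, so (1) holds.
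\end{proof}

\subsection{Auslander--McKay Correspondence}

\begin{cor}\label{AM}
Suppose that $R$ has finite type. Then $X\mapsto N_X$ is a bijection from thin models to basic MM generators. Further
\begin{enumerate}
\item Two thin models differ by the flop of a single curve if and only if their modules differ in a single indecomposable summand.
\item All thin models and all MMAs of $R$ are derived equivalent.
\end{enumerate}
\end{cor}
\begin{proof}
By the proof of \ref{main}, a basic MM generator is a summand of some $N_X$, and so equals it. The class $\delta(N_X)\in\Cl X^\circ$ is ample on $X$, so it determines $X$. This proves the bijection.\\
(1) The nef cone of $X$ is the simplicial cone spanned by the $\delta(N_i)$. By the final statement of \ref{main}, $N_X$ and $N_{X'}$ differ in a single summand if and only if the two nef cones meet in a common facet. This is the condition that $X$ and $X'$ differ by the flop of one curve.\\
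(2) This follows from \ref{IW facts}(2).
\end{proof}

\begin{cor}\label{NCCR cor}
Suppose that $R$ has an NCCR, or that some minimal model of $\Spec R$ is derived equivalent to a ring. Then $R$ has finitely many basic MM generators if and only if it is cDV. If $R$ is not cDV, it has infinitely many MMAs up to Morita equivalence.
\end{cor}
\begin{proof}
Let $c$ be the number of crepant divisors with centre $\m$. By Reid's theorem, $R$ is cDV if and only if $c=0$ \cite[5.35]{KM}, and then finiteness is \cite[1.13]{W}.

An NCCR is an MMA, and so is any ring derived equivalent to a minimal model \cite[4.16, 4.19]{IW2}. Thus MM modules exist, and by \ref{IW facts}(2) finiteness of the MM generators means that $R$ has finite type. Assume this, and let $X$ be a thin model, with $n$ curves in its closed fibre. By \ref{main}, $N_X$ is MM.

If $R$ has an NCCR, then $X$ is regular by \ref{IW facts}(3). It therefore extracts every crepant divisor, so $c=0$. If instead a minimal model $Y$ is derived equivalent to a ring, then $K_0(Y)\cong\Z^{n+1}$ by \ref{IW facts}(2). But $K_0(Y)$ surjects onto $\Z\oplus\Pic Y$, and $\operatorname{rank}\Pic Y=\operatorname{rank}\Cl Y=n+c$. Again $c=0$.

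Finally, if $R$ is not cDV then by \ref{main} the indecomposable summands of MM modules have unbounded rank. The ranks of the indecomposable summands of $M$ are determined by the Morita class of $\End_R(M)$, whose centre is $R$.
\end{proof}

For example, if $G\leq\mathrm{SL}(3,\C)$ is finite, then $\C[[x,y,z]]^G$ has finite type if and only if every element of $G$ has $1$ as an eigenvalue.

\section{Pfaffians and Genus One Curves}\label{existence section}

We now prove \ref{rigid intro}(2), then combine it with the previous sections.

\subsection{The Pfaffian Case}

\begin{lemma}\label{Pfaffian}
Suppose that $R=S/I$, where $S=\C[[x_1,\hdots,x_6]]$ and $I$ is minimally generated by five elements. Then $R$ has a non-free CM modifying module which is locally free on the punctured spectrum and has trivial determinant.
\end{lemma}
\begin{proof}
By \cite{BE}, $I$ is generated by the Pfaffians of a $5\times5$ alternating matrix $\varphi$ with entries in the maximal ideal. This gives a map $P\to S$ from the polynomial ring in ten variables, such that $R=A\otimes_PS$, where $A$ is the Pl\"ucker ring of $\mathrm{Gr}(2,5)$.

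Let $\cU$ be the dual of the tautological rank two bundle. By Bott's theorem, no twist of $\cO$, $\cU$ or $\mathrm{Sym}^2\cU$ has intermediate cohomology. Hence
\[
M:=\bigoplus\nolimits_jH^0(\cU(j))\quad\mbox{and}\quad E:=\bigoplus\nolimits_jH^0(\cU^\vee\otimes\cU(j))
\]
are CM $A$-modules, and so are perfect $P$-modules of grade three. Since $I$ also has grade three, $G:=M\otimes_PS$ and $E\otimes_PS$ are CM $R$-modules by generic perfection \cite[3.5]{BV}.

For $\p\neq\m$ the ring $R_\p$ is a hypersurface, so $\varphi$ does not vanish at $\p$. The punctured spectrum of $R$ therefore maps to the complement of the vertex in $\Spec A$. So $G$ is locally free there, of rank two and with trivial determinant. The map $E\otimes_PS\to\End_R(G)$ of reflexive modules is an isomorphism away from $\m$, hence everywhere, so $G$ is modifying. It is not free, since it needs five generators.
\end{proof}

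\subsection{Lowering the Multiplicity}
The \emph{elliptic $k$-fold point} is the curve singularity
\[
\textstyle\{(u_i)\in\prod_{i=1}^k\C[[t_i]]\mid u_1(0)=\hdots=u_k(0),\ \sum_iu_i'(0)=0\}.
\]
It is the unique Gorenstein curve singularity of genus one with $k$ branches \cite[A.3]{Smyth}.

\begin{prop}\label{contract}
Suppose that $R$ has multiplicity $k\geq5$ and reduced tangent cone. Then there exist a ring $R'$ satisfying \ref{setup} and the hypothesis of \ref{Pfaffian}, a crepant model $X\to\Spec R'$ with fibres of dimension at most one, and a closed point $p\in X$, such that
\begin{enumerate}
\item $\widehat{\cO}_{X,p}\cong R$,
\item $X$ is regular at every other point of the closed fibre.
\end{enumerate}
\end{prop}
\begin{proof}
By \ref{growth} the embedding dimension of $R$ is $k+1$. So $\gr R$ is Gorenstein by Sally's theorem \cite{Sally}, with $h$-vector $(1,k-2,1)$. For general $a,b\in\m$, the tangent cone of $R/(a,b)$ is then reduced with the same $h$-vector. Hence $R/(a,b)$ has $k$ smooth branches and is normalised by one blowup, and its $\delta$-invariant is $(k-2)+2=k$. It therefore has genus one, so it is the elliptic $k$-fold point.

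Compactify each branch to a $\PP^1$. This gives a projective Gorenstein curve $C$ with one singular point $p$, and $\omega_C\cong\cO_C$ \cite[\S3.1]{Smyth}. Set $P:=\C[[a,b]]$. Then $R$ is a flat deformation of $\widehat{\cO}_{C,p}$ over $P$. On a reduced curve there are no local-to-global obstructions to deformations, and line bundles lift. So by Grothendieck's existence theorem there is a flat projective family $\cC\to\Spec P$ with closed fibre $C$ and $\widehat{\cO}_{\cC,p}\cong R$. The total space is regular along $C\setminus p$, so it is normal and Gorenstein with rational singularities. Since $h^0(\cO_C)=1$, the direct image of $\omega_{\cC/P}$ commutes with base change. A generator of $\omega_C$ thus lifts, giving $\omega_\cC\cong\cO_\cC$.

Choose sections of $\cC$ through the points at infinity of five of the components, and let $D$ be their sum. For $j\geq1$,
\[
H^1(C,\cO_C(jD))\cong H^0(C,\cO_C(-jD))^\vee=0.
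\]
Hence $\bigoplus_jH^0(\cC,\cO(jD))$ is flat over $P$, with closed fibre $\bigoplus_jH^0(C,\cO_C(jD))$. A section of $\cO_C(jD)$ is constant on each of the other $k-5$ components. By the definition of the elliptic $k$-fold point, this closed fibre is therefore the homogeneous coordinate ring of five general concurrent lines in $\PP^4$. In particular, $D$ is base point free, and it defines a birational contraction
\[
g\colon\cC\to\cC':=\Proj\bigoplus\nolimits_jH^0(\cC,\cO(jD))
\]
with $\mathbf{R}g_*\cO_\cC=\cO_{\cC'}$. The fibres of $g$ lie in the fibres over $P$, so they have dimension at most one.

Set $R':=\widehat{\cO}_{\cC',g(p)}$ and $X:=\cC\times_{\cC'}\Spec R'$. The ring $R'$ is a flat deformation over $P$ of the elliptic $5$-fold point, which is Gorenstein and minimally defined by five quadrics in four variables. Thus $R'$ is Gorenstein and has the form required in \ref{Pfaffian}. It is normal with rational singularities, because $\cC$ is and $\mathbf{R}g_*\cO_\cC=\cO_{\cC'}$. By duality $g_*\omega_\cC=\omega_{\cC'}$, and $\omega_\cC$ is trivial, so $X$ is crepant. Properties (1) and (2) hold by construction.
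\end{proof}

\begin{thm}\label{existence}
Suppose that $R$ is not a complete intersection, and that it has reduced tangent cone or multiplicity five. Then there is a non-free rigid module $H\in\CM R$ which is locally free on the punctured spectrum and has trivial determinant. In particular, $R$ does not have finite type.
\end{thm}
\begin{proof}
If the tangent cone is reduced, take $R'$, $f\colon X\to\Spec R'$ and $p$ from \ref{contract}. If the multiplicity is five, the artinian reduction in the proof of \ref{growth} is defined by the five quadrics $xy$, $xz$, $yz$, $x^2-y^2$, $x^2-z^2$, so we may take $R'=R$ and $X=\Spec R$.

Let $G$ be the $R'$-module from \ref{Pfaffian}, and set $T:=\Hom_{R'}(N_X,G)$. Since $G$ is locally free on the punctured spectrum, it is $N_X$-local. So $T$ is rigid in $\Dsg(\Lambda)$ by \ref{rigid lemma}(1). Also $\delta(G)=0$, because $\det G$ is trivial. If $T$ were zero in $\Dsg(\Lambda)$, then $G\in\add N_X$ by \ref{nef lemma}, and $\delta(G)=0$ would force $G$ to be free. Hence $\Psi^{-1}T$ is a non-zero rigid object of $\Dsg(X)$.

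On $X^\circ$ the complex $\Psi^{-1}T$ is the vector bundle $f^*G$. So its determinant in $\Cl X$ is trivial, and by \ref{contract}(2) it is perfect away from $p$. Let $H\in\CM R$ represent its completed stalk at $p$ in $\Dsg(R)$. Then $H$ is non-free, locally free on the punctured spectrum, and has trivial determinant. It is rigid by \ref{Hom formula}.

The syzygies of a non-free indecomposable summand of $H$ are indecomposable, rigid and CM, hence modifying. Their ranks are unbounded by \ref{growth}, so $R$ does not have finite type.
\end{proof}

\subsection{Geometric Criteria}

\begin{cor}\label{terminal}
Suppose that the tangent cone of $R$ is reduced. Then $R$ is an MM module if and only if it is a $\Q$-factorial isolated complete intersection.
\end{cor}
\begin{proof}
If $R$ is MM, then $N_X=R$ for every thin model $X$. So $X=\Spec R$, which is therefore $\Q$-factorial with an isolated singularity. It is a complete intersection by \ref{existence}. The converse follows from \ref{ci thm} and \ref{rigid lemma}(2).
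\end{proof}

\begin{cor}\label{geometric}
Let $X$ be a thin model of $\Spec R$.
\begin{enumerate}
\item If $X$ has only isolated complete intersection singularities, then $R$ has finite type.
\item If some closed point $p\in X$ is not a complete intersection, and has reduced tangent cone or multiplicity five, then $R$ does not have finite type.
\end{enumerate}
\end{cor}
\begin{proof}
We use \ref{main}(3).\\
(1) Let $\cG$ be a CM sheaf which is rigid in $\Dsg(X)$. Its completed stalks at closed points are rigid by \ref{Hom formula}, and they have torsion determinant since $X$ is $\Q$-factorial. So they are free by \ref{ci thm}.\\
(2) Set $B:=\widehat{\cO}_{X,p}$, and let $H$ be the $B$-module from \ref{existence}, of rank $r$ say. We must extend it to $X$. Since $H$ is locally free on the punctured spectrum and has trivial determinant, $r-1$ general elements give a Bourbaki sequence
\[
0\to B^{r-1}\to H\to I\to0,
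\]
where $I\subset B$ has height at least two, and $V(I)$ contains no curve of the closed fibre. Then $B/I$ is finite over $R$. So $\Gamma:=\Spec B/I$ is a closed subscheme of $X$, meeting the closed fibre only at $p$. The sheaf $\cO_\Gamma$ is perfect away from $p$, since $X^\circ$ is regular, and its completed stalk at $p$ is $H[1]$ in $\Dsg(B)$. By \ref{Hom formula}, it is a non-zero rigid object of $\Dsg(X)$.
\end{proof}

\begin{remark}
The hypotheses on tangent cones in \ref{existence} and \ref{geometric} are automatic if $(\Spec R,\operatorname{div}x)$ is log canonical for some $x\in\m$. Indeed $(X,\operatorname{div}x)$ is then log canonical for every crepant model $X$. So at a closed point of multiplicity at least five, the general hyperplane section is simple elliptic or a cusp. Its tangent cone is reduced \cite{Laufer}, and hence so is that of $X$, which is Cohen--Macaulay by \cite{Sally}.
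\end{remark}

\section{Examples}\label{examples}

We use the following standard test. The class group of a complete isolated rational singularity is the second cohomology of its link \cite{Flenner}. So a quasi-homogeneous hypersurface of this kind is $\Q$-factorial provided that $1$ is not an eigenvalue of its monodromy.

\begin{example}
Consider
\[
R:=\C[[u,y,z,w]]/\big(u(u+y^2)-z(z^3+w^4)\big).
\]
Completing the square gives $x^2=\frac14y^4+z^4+zw^4$, so $R$ is not cDV. Let $X$ be the blowup of the ideal $(u,z)$. It is small, with one curve above the origin. The chart $z=tu$ is smooth, and the chart $u=sz$ is
\[
s^2z+sy^2-z^3=w^4.
\]
The left-hand side defines a smooth plane cubic, so $X$ has one singular point, which is rational. The monodromy eigenvalues there are products of a cube root of unity with a non-trivial fourth root of unity. Hence $X$ is $\Q$-factorial, and so it is thin.

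By \ref{geometric}, $R$ has finite type. Since $\Cl X$ has rank one, the only thin models are $X$ and its flop. By \ref{AM} there are exactly two basic MM generators, namely
\[
R\oplus(u,z)\quad\mbox{and}\quad R\oplus(u,z^3+w^4).
\]
Blowing up the singular point of $X$ gives a crepant resolution. Its exceptional surface is invisible to the modifying modules.
\end{example}

That surface is a cone over an elliptic curve, and so contributes odd cohomology. One might hope that odd cohomology is the only obstruction to a crepant resolution having a tilting bundle. The next example shows that it is not.

\begin{example}
Consider $R:=\C[[x,y,z,w]]/(x^2+y^3+z^{11}+w^{11})$. It is rational, since $\frac12+\frac13+\frac2{11}>1$. It is $\Q$-factorial, since $\frac12+\frac i3+\frac j{11}$ is never an integer. Thus $R$ is its only basic modifying generator.

A crepant resolution is obtained in three steps; the geometry is that of point-like $E_8$ instantons \cite{AM}. First, the weighted blowup with weights $(3,2,1,1)$ is crepant, and a typical chart is
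\[
x^2+y^3+e^5(1+w^{11})=0.
\]
It is singular along a $\PP^1$, generically of type $E_8$, with eleven special points $x^2+y^3+e^5v=0$. Second, the same weighted blowup at each special point is crepant. Its charts are $x^2+y^3+v=0$ and $x^2+y^3+e^5=0$, each multiplied by a line. This leaves an equisingular $\PP^1$ of $E_8$ singularities, and the third step is to resolve these. Call the result $Y$.

Let $\LL$ be the class of the affine line in the Grothendieck ring of varieties. Each of the twelve weighted blowups replaces a point by a surface of class $1+\LL+\LL^2$, and the last step adds $8(\LL+\LL^2)$. So the closed fibre of $Y$ has class $1+20\LL+20\LL^2$. Its cohomology is pure, because the $\C^*$-action contracts the resolution of the affine hypersurface onto it. Hence it has no odd cohomology, and its even Betti numbers are $1,20,20$. Nevertheless, $Y$ is not derived equivalent to any ring, by \ref{NCCR cor}.
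\end{example}

\appendix
\section{Conjectures}

The proof of \ref{existence} needs smooth branches to contract, and this is the only reason for its hypothesis on the tangent cone.

\begin{conj}
Every $R$ which is not a complete intersection has a non-free rigid CM module with trivial determinant.
\end{conj}

This would make \ref{terminal} and \ref{geometric intro} independent of tangent cones. For thin models that are singular along curves, we suggest also testing the singularities obtained by contracting those curves.

\begin{conj}
$R$ has finite type if and only if every crepant model of $\Spec R$ with fibres of dimension at most one is locally a complete intersection.
\end{conj}

\end{document}
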